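\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\pf}[1]{\par\noindent{\bf #1}\ }
\newcommand{\qed}{\ $\Box$\par\vspace{5pt}}

\begin{document}
\title{Generic blow-up profiles and blow-up sets\\ for a nonlinear fractional diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how a generic nonnegative solution of
$$
\partial_t u+(-\Delta)^{\frac{\theta}{2}}u=u^p\quad\mbox{in}\quad\R^N\times(0,T)
$$
blows up, for all $N\ge1$, $0<\theta<2$ and $p>1$. For an open and dense subset of the initial functions leading to blow-up, the solution has the profile
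$$
\big[(p-1)\big(T-t+Q(x-a)\big)\big]^{-\frac1{p-1}},
$$
where $a\in\R^N$ and $Q$ is a positive definite quadratic form. Its blow-up set is $\{a\}$ if $p>1+2/(N+2)$, and it is the whole space if $p\le1+2/(N+2)$. In the first case we find the singularity of $u(\cdot,T)$. In the second case we find the exact rate and shape of the blow-up away from $a$.
\end{abstract}

\section{Introduction}
We study the formation of singularities in the Cauchy problem
\begin{equation}\label{P}
\partial_t u+(-\Delta)^{\frac{\theta}{2}}u=u^p\quad\mbox{in}\quad\R^N\times(0,T),
\qquad u(x,0)=\varphi(x)\quad\mbox{in}\quad\R^N,
\end{equation}
where $N\ge1$, $0<\theta<2$ and $p>1$. Let $X$ be the space of continuous functions vanishing at infinity, with the supremum norm. We take $\varphi$ in the cone $X_+$ of its nonnegative elements. A solution of \eqref{P} is a function $u\in C([0,T);X_+)$ such that
\begin{equation}\label{Duh}
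u(t)=S(t)\varphi+\int_0^tS(t-s)u(s)^p\,ds,
\end{equation}
where $S(t)f:=G(\cdot,t)*f$ and $G$ is the fractional heat kernel. There is a unique solution $u=u_\varphi$ with a maximal existence time $T=T(\varphi)$, and $\|u(t)\|_\infty\to\infty$ as $t\to T$ if $T<\infty$. This happens for large data, and by Sugitani~\cite{S} for every $\varphi\ne0$ if $p\le1+\theta/N$. The blow-up set $B(u)$ consists of the points $x$ such that $u$ is unbounded in every neighborhood of $(x,T)$. We put
$$
\gamma:=\frac1{p-1},\qquad\kappa:=\gamma^\gamma,\qquad\tau:=T-t,
$$
so that $\kappa\tau^{-\gamma}$ solves $U'=U^p$.
\vspace{5pt}

Let us first recall the case $\theta=2$. Single point blow-up of radially decreasing solutions goes back to Weissler~\cite{W} and Friedman and McLeod~\cite{FM}. For Sobolev subcritical $p$ and suitably decaying data, Giga and Kohn~\cite{GK} proved that $B(u)$ is compact and that $\tau^\gamma u(x,t)\to\kappa$ at each of its points. The profile
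\begin{equation}\label{log}
\kappa\Big(\tau+\frac{p-1}{4p}\frac{|x-a|^2}{|\log\tau|}\Big)^{-\gamma}
\end{equation}
occurs and is stable (see \cite{BK} and \cite{MZ}), and Herrero and Vel\'azquez~\cite{HV} showed that it is generic if $N=1$. For supercritical $p$, Matano and Merle~\cite{MM} showed that the bound $\|u(t)\|_\infty\le C\tau^{-\gamma}$ is generic among radial solutions.

Much less is known if $0<\theta<2$. Ferreira and de Pablo~\cite{FP} obtained the bound $\|u(t)\|_\infty\le C\tau^{-\gamma}$ when $p<1+\theta/N$ or when $u$ is strictly increasing in time. Deng, Sire, Wei and Wu~\cite{DSWW} found a monotonicity formula and a Liouville theorem of Giga--Kohn type for $\theta=1$, $N\le4$ and a part of the subcritical range. (See \cite{SWWY} for the operator $(\partial_t-\Delta)^\sigma$.) To our knowledge, the blow-up set and the counterpart of \eqref{log} have not been determined for \eqref{P}. In particular, it has remained open whether radially decreasing solutions blow up only at the origin. The localization arguments used for $\theta=2$ are obstructed by the algebraic tail of $G$.
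\vspace{5pt}

Ishige, Kawakami and Michihisa~\cite{IKM} dealt with this tail in the study of the large time behavior of small solutions. By a Taylor expansion of the kernel they showed that the tail of $S(t)f$ is carried by finitely many moments of $f$. Once these are removed, the remainder obeys weighted estimates whose exponent $K$ is no longer restricted to $K<\theta$. We use the lowest order case of their expansion as $t\to T$. Away from the peak of $u$, we replace the concentrating source $u^p$ by its zeroth moment, and this moment decides the blow-up set. At the peak a similar pattern appears for the linearized equation: after the leading Taylor coefficient is removed, the remainder obeys an estimate with the weight $|x-a|$, even if $\theta\le1$. Our aims are
\begin{itemize}
\item[(i)] to show that generic blow-up has the exact rate $\kappa\tau^{-\gamma}$, with no restriction on $p$;
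\item[(ii)] to find the blow-up profile, and to prove in every dimension that it generically has a single nondegenerate peak;
\item[(iii)] to determine the generic blow-up set.
\end{itemize}

To state the results, we define
$$
\cB:=\{\varphi\in X_+:T(\varphi)<\infty\},\qquad
\cO:=\Big\{\varphi\in\cB:\lim_{t\to T}\tau^\gamma\|u_\varphi(t)\|_\infty=\kappa\Big\}.
$$
The first theorem concerns the rate.
\begin{theorem}\label{T1}
Let $N\ge1$, $0<\theta<2$ and $p>1$.
\begin{itemize}
\item[{\rm(a)}] The set $\cO$ is open in $X_+$, and $T$ is continuous on $\cO$. If $\varphi\in X_+\setminus\{0\}$ has bounded second derivatives, then $\lambda\varphi\in\cO$ for all large $\lambda$.
\item[{\rm(b)}] For every $\varphi\in X_+$, the set $\{\lambda>0:\lambda\varphi\in\cB\setminus\cO\}$ has Hausdorff dimension at most
$$
\frac{p\theta}{\theta+2(p-1)}<1.
$$
In particular, $\cO$ is dense in $\cB$.
\end{itemize}
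\end{theorem}
The second theorem concerns the profile.
\begin{theorem}\label{T2}
Let $N\ge1$, $0<\theta<2$ and $p>1$.
\begin{itemize}
\item[{\rm(a)}] Let $\varphi\in\cO$. There is a nonempty compact set $\Sigma$ such that $\tau^\gamma u(x,t)\to0$ as $t\to T$ for $x\notin\Sigma$, while for each $a\in\Sigma$ there is a quadratic form $Q_a\ge0$ with
\begin{equation}\label{prof}
\lim_{t\to T}\tau^\gamma u(a+\sqrt\tau\,\xi,t)=\Phi(\xi):=\kappa\big(1+Q_a(\xi)\big)^{-\gamma}
\end{equation}
locally uniformly for $\xi\in\R^N$.
\item[{\rm(b)}] The set
$$
\cG:=\{\varphi\in\cO:\mbox{$\Sigma$ is a single point $a$ and $Q_a$ is positive definite}\}
$$
is open in $X_+$ and dense in $\cB$. For $\varphi\in\cG$ the convergence \eqref{prof} is uniform in $\R^N$.
\item[{\rm(c)}] Every radially symmetric nonincreasing $\varphi\in\cO$ belongs to $\cG$.
\end{itemize}
\end{theorem}
The set $\Sigma$ need not be the blow-up set. This is governed by an exponent which does not depend on $\theta$.
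\begin{theorem}\label{T3}
Let $N\ge1$, $0<\theta<2$ and $p_*:=1+2/(N+2)$.
\begin{itemize}
\item[{\rm(a)}] Let $p>p_*$ and $\varphi\in\cG$. Then $B(u)=\{a\}$, the limit $u(x,T):=\lim_{t\to T}u(x,t)$ exists for $x\ne a$, and
$$
\lim_{x\to a}Q_a(x-a)^\gamma\,u(x,T)=\kappa.
$$
\item[{\rm(b)}] Let $1<p\le p_*$ and $\varphi\in\cO$. Then $u(x,t)\to\infty$ as $t\to T$ for every $x\in\R^N$, so that $B(u)=\R^N$. If $\varphi\in\cG$, then
$$
\lim_{t\to T}\frac{u(x,t)}{\mu(t)}=\frac{c_{N,\theta}\|\Phi\|_1}{|x-a|^{N+\theta}},
\qquad\mu(t):=\int_0^t(T-s)^{\frac N2-\gamma}\,ds,
$$
locally uniformly in $\R^N\setminus\{a\}$, where $c_{N,\theta}$ is the constant in \eqref{Lam}.
\end{itemize}
\end{theorem}
\begin{remark}
{\rm(i)} By Theorems~{\rm\ref{T1}(a)} and {\rm\ref{T2}(c)}, Theorem~{\rm\ref{T3}} applies to all large multiples of any nonzero radially nonincreasing $\varphi\in C_c^2(\R^N)$. Hence single point blow-up of radially decreasing solutions, and both of the conclusions of {\rm\cite{GK}} recalled above, are false for \eqref{P} if $p\le p_*$.

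\noindent{\rm(ii)} In contrast with \eqref{log}, the profile \eqref{prof} contains no logarithm, and $Q_a$ is not universal. Indeed, the scaling $u\mapsto\lambda^\gamma u(\lambda^{1/\theta}x,\lambda t)$ multiplies $Q_a$ by $\lambda^{2/\theta-1}$.

\noindent{\rm(iii)} We do not describe the solutions with $\varphi\in\cB\setminus\cO$, and we do not decide whether this set is empty for subcritical $p$.
\end{remark}

Besides the lowest order expansion from \cite{IKM}, we borrow the concave truncation of Brezis, Cazenave, Martel and Ramiandrisoa~\cite{BCMR}, and the use of convex sets of initial data, which goes back to Lions~\cite{L}. Generic behavior has been studied along monotone families of data in \cite{MM} and, for free boundaries, in \cite{FRS}. Fractional dissipation was treated as a lower order term at the blow-up scale in \cite{OP} for the Burgers equation.

Section~2 collects properties of the kernel and of the solutions, and Section~3 proves Theorem~\ref{T1}. Section~4 expands the solution near $\Sigma$. Section~5 expands the solutions of the linearized equation and completes the proof of Theorem~\ref{T2}. Section~6 proves Theorem~\ref{T3}.

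\section{Preliminaries}
The letters $C$ and $c$ stand for positive constants independent of $x$ and $t$, and $f\asymp g$ means $cg\le f\le Cg$. We write
\begin{equation}\label{Lam}
\Lambda f(x):=(-\Delta)^{\frac\theta2}f(x)=\frac{c_{N,\theta}}2\int_{\R^N}\frac{2f(x)-f(x+y)-f(x-y)}{|y|^{N+\theta}}\,dy.
\end{equation}
We use the following facts (see \cite{BG} and \cite[Section~2]{IKM}).
\begin{itemize}
\item[({\bf G})]
\begin{itemize}
\item[(i)] $G(\cdot,t)$ is a probability mixture of centered Gauss kernels, and $G(x,t)=t^{-N/\theta}G(t^{-1/\theta}x,1)$;
\item[(ii)] $G(x,t)\asymp t(t^{1/\theta}+|x|)^{-N-\theta}$ and $|\nabla^kG(x,t)|\le C_kt(t^{1/\theta}+|x|)^{-N-\theta-k}$ for $k\ge1$;
\item[(iii)] $t^{-1}G(x,t)\to c_{N,\theta}|x|^{-N-\theta}$ as $t\to0$, locally uniformly for $x\ne0$.
\end{itemize}
\end{itemize}
The first lemma is a pointwise form of the lowest order expansion in \cite[Lemma~2.2]{IKM}.
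\begin{lemma}\label{Lmom}
Let $0\le K\le1$, and let $F\in L^1(\R^N)$ vanish outside $B(0,r)$. Then, for $|x|\ge2r$ and $t>0$,
$$
\Big|[S(t)F](x)-G(x,t)\int F\,dy\Big|\le Ct|x|^{-N-\theta-K}\int|y|^K|F|\,dy.
$$
In particular, $|[S(t)F](x)|\le Ct|x|^{-N-\theta}\|F\|_1$.
\end{lemma}
\pf{Proof.}
If $|y|\le|x|/2$, then ({\bf G})-(ii) gives
$$
|G(x-y,t)-G(x,t)|\le Ct|y||x|^{-N-\theta-1}\le Ct|y|^K|x|^{-N-\theta-K}.
$$
We multiply by $|F(y)|$ and integrate.\qed

Let $u=u_\varphi$ with $\varphi\ne0$. For $0\le s\le t<T$, let $P(t,s):X\to X$ be the evolution operator of the linearized equation
\begin{equation}\label{lin}
\partial_tz+\Lambda z=pu^{p-1}z.
\end{equation}
\begin{lemma}\label{Lreg}
Let $0\le s<t_1<t_2<T$ and $k\ge0$. Then
$$
|\nabla^ku(x,t)|\le Cu(x,t),\qquad\|\nabla^kP(t,s)f\|_\infty\le C\|f\|_\infty
$$
for $x\in\R^N$, $t\in[t_1,t_2]$ and $f\in X$. The constant depends on $u$ only through an upper bound for $u$ on $\R^N\times[0,t_2]$.
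\end{lemma}
\pf{Proof.}
We have $S(t)\varphi\le u(t)\le CS(t)\varphi$ on $[0,t_2]$. Fix $x_0$ and set $b:=[S(1)\varphi](x_0)$ and $v:=u/b$. By ({\bf G})-(ii), for $t\in[t_1/2,t_2]$,
$$
v\asymp1\quad\mbox{in }B(x_0,1),\qquad
\int\frac{v(y,t)\,dy}{(1+|y-x_0|)^{N+\theta}}\le\frac Cb[S(t+1)\varphi](x_0)\le C.
$$
Moreover $\partial_tv+\Lambda v=b^{p-1}v^p\le Cv$ in the integral sense. We write Duhamel's formula starting from a time in $[t_1/2,t_1)$ and split the source by a cutoff function equal to one near $x_0$. By ({\bf G})-(ii), the initial term and the outer part have bounded $x$-derivatives of every order in a smaller cylinder. The inner part gains $\theta/2$ derivatives over the source, because $S(t)$ maps the H\"older--Zygmund space $C^\sigma$ to $C^{\sigma+\theta/2}$ with norm $O(t^{-1/2})$ as $t\to0$. Since $v\asymp1$, the function $v^p$ is locally as regular as $v$. Finitely many repetitions give $|\nabla^kv(x_0,t)|\le C$ on $[t_1,t_2]$.

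It follows that all $x$-derivatives of $u^{p-1}$ are bounded on compact subintervals of $(0,T)$. The same iteration for \eqref{lin}, without cutoff, gives the second estimate.\qed

Thus the solutions are classical for positive times, and we use the comparison principle freely. By interpolation, $u_\varphi(t)$ depends continuously on $\varphi$ in $C_b^2(\R^N)$ for fixed $0<t<T(\varphi)$.
\begin{lemma}\label{Lconv}
\begin{itemize}
\item[{\rm(a)}] $T(\varphi)$ is nonincreasing in $\varphi$, and the set $\{\varphi\in X_+:T(\varphi)\ge T_0\}$ is convex for every $T_0>0$.
\item[{\rm(b)}] If $\varphi,\varphi+\psi\in X_+$, then $u_{\varphi+\psi}(t)\ge u_\varphi(t)+P(t,0)\psi$ as long as both solutions exist.
\item[{\rm(c)}] If $0<\epsilon<1$, then $u_{(1-\epsilon)\varphi}\le\kappa\epsilon^{-\gamma}\|\varphi\|_\infty$ for $0\le t<T(\varphi)$.
\end{itemize}
\end{lemma}
\pf{Proof.}
Since $s\mapsto s^p$ is convex, a convex combination of solutions is a supersolution of \eqref{P}, and $u_{\varphi+\psi}-u_\varphi$ is a supersolution of \eqref{lin}. Comparison gives (a) and (b).

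For (c) we follow \cite{BCMR}. Let $g(s):=s(1+bs^{p-1})^{-\gamma}$ with $b:=\epsilon/(\gamma\|\varphi\|_\infty^{p-1})$. Then $g$ is concave and $g'(s)s^p=g(s)^p$. Hence $\Lambda g(u)\ge g'(u)\Lambda u$, and $g(u_\varphi)$ is a supersolution of \eqref{P}. Since $g(\varphi)\ge(1-\epsilon)\varphi$ and $g\le b^{-\gamma}$, assertion~(c) follows.\qed
\begin{lemma}\label{Lrange}
For $0<t<T$ the range of $P(t,0)$ is dense in $X$.
\end{lemma}
\pf{Proof.}
We use the following backward uniqueness theorem (see \cite{BT}). Let $A$ be a nonnegative self-adjoint operator in a Hilbert space $H$, and let $I$ be a compact interval. If $\zeta\in H^1(I;H)\cap L^2(I;D(A))$ satisfies $\|\zeta'+A\zeta\|\le C\|\zeta\|$ and vanishes at the right end of $I$, then $\zeta\equiv0$.

Let a finite signed measure $\nu$ annihilate the range, and put $\zeta(r):=P(t,t-r)^*\nu$. This is the mild solution of $\partial_r\zeta+\Lambda\zeta=pu(t-r)^{p-1}\zeta$ with initial value $\nu$, and $|\zeta(r)|\le CS(r)|\nu|$. By maximal regularity in $L^2$, it belongs to the above class on $[r_0,t]$ for every $r_0>0$. Since $\zeta(t)=0$, we get $\zeta(r)=0$ for all $r>0$. Letting $r\to0$ gives $\nu=0$.\qed

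\section{Proof of Theorem~\ref{T1}}
Set
$$
q:=1+\frac{2(p-1)}\theta>p,\qquad\delta:=\frac{2-\theta}8,\qquad M(t):=\|u(t)\|_\infty,
$$
$$
d_y(x,t):=2u(x,t)-u(x+y,t)-u(x-y,t),\qquad D(t):=\sup_{x\in\R^N,\ y\ne0}\frac{d_y(x,t)}{|y|^2}.
$$
By convexity, $d_y$ is a subsolution of \eqref{lin}. Therefore
\begin{equation}\label{D}
D(t)\le D(t_0)\Pi(t),\qquad\Pi(t):=\exp\Big(p\int_{t_0}^tM^{p-1}\,ds\Big),\qquad t_0\le t<T.
\end{equation}
Since $d_y\le\min\{D|y|^2,2M\}$, formula \eqref{Lam} gives $\Lambda u\le C_0M^{1-\theta/2}D^{\theta/2}$ with $C_0=C_0(N,\theta)$. The function $M$ is locally Lipschitz in $(0,T)$. Evaluating the equation at a maximum point, we obtain
\begin{equation}\label{M}
M^p\big[1-C_0(D/M^q)^{\frac\theta2}\big]\le M'\le M^p\qquad\mbox{for almost all $t$}.
\end{equation}
In particular, $M\ge\kappa\tau^{-\gamma}$ if $T<\infty$. We define $\epsilon_0>0$ by $C_0\epsilon_0^{\theta/2}=(q-p)/(2q)$. The next lemma says that a solution which is flat at one time stays flat.
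\begin{lemma}\label{Lflat}
Let $\varphi\in X_+\setminus\{0\}$, and assume that $D(t_0)\le\epsilon_0M(t_0)^q$ for some $t_0\in[0,T)$. Then $T<\infty$, and $W:=\gamma M^{1-p}$ satisfies
\begin{equation}\label{W}
\frac\tau2\le W(t)\le\tau,\qquad\tau-W(t)\le\tau\Big(\frac\tau{W(t_0)}\Big)^{2\delta},\qquad t_0\le t<T.
\end{equation}
In particular, $\varphi\in\cO$. Conversely, if $\varphi\in\cO$, then $D(t)/M(t)^q\to0$ as $t\to T$.
\end{lemma}
\pf{Proof.}
Put $Z(t):=\epsilon_0M(t_0)^q\Pi(t)/M(t)^q$. Then $D/M^q\le Z$ by \eqref{D}, and \eqref{M} yields
$$
(\log Z)'\le M^{p-1}\big(p-q+qC_0Z^{\frac\theta2}\big).
$$
The last factor equals $-(q-p)/2$ at $Z=\epsilon_0$. Hence $Z\le\epsilon_0$ on $[t_0,T)$ and
$$
(\log Z)'\le-\frac{q-p}2M^{p-1}\le-\frac{q-p}2(\log M)'.
$$
Since $\gamma(q-p)\theta/4=2\delta$, it follows that $C_0Z^{\theta/2}\le\frac12\min\{1,(W/W(t_0))^{2\delta}\}$. Thus \eqref{M} becomes
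$$
-1\le W'\le-1+\tfrac12\min\big\{1,(W/W(t_0))^{2\delta}\big\}.
$$
So $T<\infty$, and integration over $(t,T)$ gives \eqref{W}.

If $\varphi\in\cO$, then $pM^{p-1}=(\gamma+1+o(1))/\tau$. By \eqref{D} with any $t_0>0$, we get $D\le\tau^{-\gamma-1-o(1)}$. On the other hand, $M^q\ge c\tau^{-\gamma-2/\theta}$ and $2/\theta>1$. This proves the converse.\qed

\pf{Proof of Theorem~\ref{T1}.}
We begin with assertion~(a). Let $\varphi\in\cO$. By Lemma~\ref{Lflat}, $D(t_0)<\epsilon_0M(t_0)^q$ for every $t_0$ close to $T$. For fixed $t_0$ this inequality persists for $\tilde\varphi$ near $\varphi$. Hence $\tilde\varphi\in\cO$, and \eqref{W} gives $0<T(\tilde\varphi)-t_0\le3(T-t_0)$. So $\cO$ is open and $T$ is continuous on it. For the initial function $\lambda\varphi$, the ratio $D(0)/M(0)^q$ is proportional to $\lambda^{1-q}$. Lemma~\ref{Lflat} with $t_0=0$ then gives the rest of (a).

We turn to assertion~(b). Let $\varphi\in\cB\setminus\cO$. By Lemma~\ref{Lflat},
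\begin{equation}\label{bad}
D(t)\ge\epsilon_0M(t)^q\ge c\tau^{-\gamma q},\qquad0\le t<T.
\end{equation}
Put $z(t):=P(t,0)\varphi$. At $t=T/2$ we have $z\ge S(t)\varphi\ge cu$, so that $d_y\le C|y|^2z$ by Lemma~\ref{Lreg}. By comparison this inequality holds for all later times. For $0<\epsilon<1$, Lemma~\ref{Lconv}~(b) and (c) give
$$
\epsilon z(t)\le u_{(1+\epsilon)\varphi}(t)\le C\epsilon^{-\gamma},\qquad t<T((1+2\epsilon)\varphi).
$$
Since $\gamma+1=\gamma p$, we obtain $D(t)\le C\epsilon^{-\gamma p}$ for $T/2\le t<T((1+2\epsilon)\varphi)$. Together with \eqref{bad}, this shows that
\begin{equation}\label{drop}
T(\varphi)-T((1+2\epsilon)\varphi)\ge c\,\epsilon^{p/q},\qquad0<\epsilon<1.
\end{equation}

Now let $\varphi\in X_+$ be arbitrary. On the interior of the interval $\{\lambda:\lambda\varphi\in\cB\}$, the nondecreasing function $-T(\lambda\varphi)$ defines a locally finite measure. By \eqref{drop}, this measure has positive upper $(p/q)$-dimensional density at each $\lambda$ with $\lambda\varphi\notin\cO$. By the Vitali covering lemma, these $\lambda$ form a set of $\sigma$-finite $(p/q)$-dimensional Hausdorff measure. Since $p/q=p\theta/(\theta+2(p-1))$, assertion~(b) follows.\qed

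\section{Expansion of the solution near its peaks}
In Sections~4--6 we assume $\varphi\in\cO$. We fix $t_0>0$ with $0<T-t_0<1$ and $D(t_0)<\epsilon_0M(t_0)^q$, and we consider $t\in[t_0,T)$. By \eqref{W}, $(p-1)M^{p-1}=\tau^{-1}+O(\tau^{2\delta-1})$. Hence
\begin{equation}\label{size}
M\asymp\tau^{-\gamma},\qquad\exp\Big((p-1)\int_{t_0}^tM^{p-1}ds\Big)\asymp\tau^{-1},\qquad\Pi\asymp\tau^{-\gamma-1}\asymp M^p.
\end{equation}
The constants of this section depend on $u$ only through $T-t_0$ and the bounds in Lemmas~\ref{Lreg} and \ref{Lflat}. They are therefore uniform for initial functions near $\varphi$. We put $\ell:=\tau^{(1+\delta)/2}$. Since $1-\theta/2=4\delta$, we have
\begin{equation}\label{gain}
\tau\ell^{-\theta}\le\tau^{3\delta}.
\end{equation}
\begin{lemma}\label{Lder}
For $x\in\R^N$, $t\in[t_0,T)$ and $k\ge0$,
$$
|\nabla u|\le C\tau^{-\frac12}u,\qquad|\nabla^ku|\le C_k\ell^{-k}u,\qquad|\nabla^k\Lambda u|\le C_k\ell^{-k-\theta}M.
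$$
\end{lemma}
\pf{Proof.}
Fix $y$, and put $u_\pm:=u(\cdot\pm y,\cdot)$ and $\bar u:=\sqrt{u_+u_-}$. Since the geometric mean is concave,
$$
\partial_t\bar u+\Lambda\bar u\ge\tfrac12\bar u\,(u_+^{p-1}+u_-^{p-1})\ge\bar u^p.
$$
If $\sigma(t)\ge0$ solves $\sigma'=(p-1)M^{p-1}\sigma$, then
$$
(\partial_t+\Lambda)(e^{-\sigma}u)\le e^{-\sigma}u^p\big(1-(p-1)\sigma\big)\le(e^{-\sigma}u)^p.
$$
By Lemma~\ref{Lreg}, $\bar u\ge e^{-\sigma}u$ at $t=t_0$ if $\sigma(t_0)=C|y|^2$. Comparison and \eqref{size} give $\bar u\ge e^{-C|y|^2/\tau}u$, that is, $\nabla^2\log u\ge-C\tau^{-1}I$. Since $\log u\le\log M$, Taylor's formula implies that $|\nabla\log u|^2\le C\tau^{-1}\log(M/u)$. Consequently
$$
\big|(\partial_t+\Lambda-u^{p-1})\partial_iu\big|=(p-1)u^{p-1}|\partial_iu|\le C\tau^{-\frac32}u.
$$
As $(\partial_t+\Lambda-u^{p-1})(b(t)u)=b'u$, comparison with $\pm C\tau^{-1/2}u$ proves the first estimate.

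Let $|\alpha|=k\ge2$, and assume the second estimate for lower orders. Then
$$
\big|(\partial_t+\Lambda-pu^{p-1})\partial_x^\alpha u\big|\le C\tau^{-1}\ell^{-k}u.
$$
Hence $|\partial_x^\alpha u|\le b(t)u$, where $b'=(p-1)M^{p-1}b+C\tau^{-1}\ell^{-k}$ and $b(t_0)=C$. By \eqref{size} and $k(1+\delta)/2>1$,
$$
b(t)\le C\tau^{-1}\Big(1+\int_{t_0}^t\ell(s)^{-k}\,ds\Big)\le C\ell^{-k}.
$$
The third estimate follows from the second by splitting the integral \eqref{Lam} at $|y|=\ell$.\qed

We now introduce $w:=\gamma u^{1-p}$, so that $u=\kappa w^{-\gamma}$ and
$$
\partial_tw=-1+E,\qquad E:=u^{-p}\Lambda u.
$$
For $R\ge2$ the set $H_R(t):=\{x:w(x,t)\le R\tau\}$ is nonempty and compact. On this set $u\ge c_RM$. Thus Lemma~\ref{Lder} and \eqref{gain} give
\begin{equation}\label{E}
|\nabla^kE|\le C_R\,\tau^{\delta-\frac k2}\quad\mbox{on }H_R(t),\qquad0\le k\le3.
\end{equation}
In particular, $\partial_t(w-R\tau)=R-1+E>0$ wherever $w=R\tau$, provided that $\tau$ is small. So there is $s_R\in[t_0,T)$ such that
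\begin{equation}\label{nest}
H_R(t)\subset H_R(s)\qquad\mbox{for }s_R\le s\le t<T.
\end{equation}
Increasing $t_0$, we may assume that $s_2=t_0$. If $a\in H_R(t)$ for all $t\ge s_R$, then $w(a,t)=\tau+O(\tau^{1+\delta})$ by \eqref{E}. Hence the nonempty compact set
$$
\Sigma:=\bigcap_{s_R\le t<T}H_R(t)
$$
does not depend on $R\ge2$, and $\tau^\gamma u(x,t)\to0$ for $x\notin\Sigma$. By the first estimate of Lemma~\ref{Lder}, for every $L>0$ there is $R$ such that
\begin{equation}\label{core}
\{x:|x-a|\le L\sqrt\tau\}\subset H_R(t)\qquad\mbox{for }a\in\Sigma,\ t\in[t_0,T).
\end{equation}
\begin{lemma}\label{Lexp}
For each $a\in\Sigma$ there is a quadratic form $Q_a\ge0$ such that
\begin{gather}
|\nabla^2w(a,t)-\nabla^2Q_a|\le C\tau^\delta,\label{Hess}\\
|w(x,t)-\tau-Q_a(x-a)|\le C_R\big(\tau+|x-a|^2\big)^{1+\delta}\quad\mbox{for }x\in H_R(t).\label{exp}
\end{gather}
\end{lemma}
\pf{Proof.}
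Put $d:=|x-a|$. If $d\le\sqrt\tau$, then by \eqref{core} we may integrate \eqref{E} at the point $x$ over $(t_0,t)$. Since $\delta<1/2$, this gives $|\nabla^3w(x,t)|\le C\tau^{\delta-1/2}$. At $x=a$ we may integrate up to $T$. Thus $\nabla^2w(a,t)$ has a bounded limit, which defines $Q_a$, and \eqref{Hess} holds. Lemma~\ref{Lder} shows that $\nabla w(a,t)\to0$, whence $|\nabla w(a,t)|\le C\tau^{1/2+\delta}$. Taylor's formula now gives
\begin{equation}\label{in}
w(x,t)=\tau+Q_a(x-a)+O(\tau^{1+\delta})\qquad\mbox{for }d\le\sqrt\tau.
\end{equation}
Since $w\ge W=\tau+o(\tau)$, we have $Q_a\ge0$.

Let $x\in H_R(t)$ and $d>\sqrt\tau$, and put $s:=T-d^2<t$. If $s\ge s_R$, then $x$ lies in $H_R$ throughout $[s,t]$ by \eqref{nest}. We apply \eqref{in} at time $s$ and integrate \eqref{E} over $(s,t)$ to obtain \eqref{exp}. If $s<s_R$, then $d\ge c_R$, and \eqref{exp} holds because its left-hand side is at most $R\tau+Cd^2$.\qed

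\pf{Proof of Theorem~\ref{T2}, first part.}
Assertion~(a) follows from the properties of $\Sigma$, \eqref{core} and \eqref{exp}.

Let $\varphi\in\cG$. The compact sets $H_R(t)$ decrease to $\{a\}$ and $Q_a$ is positive definite. Hence \eqref{exp} implies that
\begin{equation}\label{trap}
H_R(t)\subset B(a,L_R\sqrt\tau),\qquad t_0\le t<T,
\end{equation}
for some $L_R\ge1$. Outside this ball $\tau^\gamma u\le\kappa R^{-\gamma}$. Since $R$ is arbitrary and $\Phi$ vanishes at infinity, \eqref{prof} is uniform in $\R^N$.

We show that $\cG$ is open. Letting $t\to T$ in \eqref{exp}, we find that
\begin{equation}\label{iso}
Q_a(a'-a)\le C|a'-a|^{2+2\delta}\qquad\mbox{for }a,a'\in\Sigma
\end{equation}
for every initial function in $\cO$, with a locally uniform constant. Let $\varphi_n\to\varphi\in\cG$, and let $\Sigma_n$ and $w_n$ correspond to $\varphi_n$. For fixed $t$ we have $\Sigma_n\subset H_3(t)$ if $n$ is large, so $\Sigma_n$ converges to $\{a\}$. If $a_n\in\Sigma_n$, then $\nabla^2w_n(a_n,t)\to\nabla^2w(a,t)$ for fixed $t$. By \eqref{Hess} and the continuity of $T$, the forms at $a_n$ converge to $Q_a$. They are thus uniformly positive definite, and \eqref{iso} forces $\Sigma_n=\{a_n\}$ for large $n$.\qed

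\section{Linearized equation and genericity}
Fix $a\in\Sigma$ and define the weight
$$
\omega(x,t):=\min\{1,\,|x-a|+\sqrt\tau\}.
$$
Since $\min\{1,|y|\}\le|y|^{\theta/2}$ and $\omega\ge\sqrt\tau$, we have
\begin{equation}\label{om}
\omega(x+y,t)^K\le\omega(x,t)^K\big(1+\tau^{-\frac12}|y|^{\frac\theta2}\big),\qquad0\le K\le1.
\end{equation}
Moreover $\int|y|^{\theta/2}G(y,r)\,dy=Cr^{1/2}$. Therefore
\begin{equation}\label{Som}
S(t-s)\omega(s)^K\le C\omega(s)^K\le C\Big(\frac{T-s}\tau\Big)^{\frac12}\omega(t)^K,\qquad t_0\le s\le t<T.
\end{equation}

Let $t_1\in[t_0,T)$ and $\tau_1:=T-t_1$. For $f\in X$ we put
$$
z(t):=P(t,t_1)f,\qquad v:=z/\Pi,\qquad h:=z/u^p.
$$
Then
\begin{gather}
\partial_tv+\Lambda v+Vv=0,\qquad V:=p(M^{p-1}-u^{p-1})\ge0,\label{v}\\
\partial_th=\Pi u^{-p}\big(-\Lambda v+p\,v\,u^{-1}\Lambda u\big).\label{h}
\end{gather}
By \eqref{size} and \eqref{core}, $\Pi u^{-p}\asymp1$ for $|x-a|\le L\sqrt\tau$. The coefficients $m_0^a$ and $m_1^a$ below resemble the moments in \cite{IKM}.
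\begin{lemma}\label{Llin}
\begin{itemize}
\item[{\rm(a)}] The limit $m_0^a(f):=\lim_{t\to T}h(a,t)$ defines a bounded linear functional on $X$.
\item[{\rm(b)}] The limit $m_1^a(f):=\lim_{t\to T}\nabla h(a,t)$ defines a bounded linear map from $\ker m_0^a$ to $\R^N$. For $f\in\ker m_0^a$ and $\xi\in\R^N$,
\begin{equation}\label{jet}
\lim_{t\to T}\tau^{-\frac12}h(a+\sqrt\tau\,\xi,t)=m_1^a(f)\cdot\xi.
\end{equation}
\item[{\rm(c)}] Assume that $f\in\ker m_0^a$ has bounded derivatives of every order and that
\begin{equation}\label{hyp}
|v|+\sqrt\tau\,|\nabla v|+\ell^2|\nabla^2v|+\ell^3|\nabla^3v|\le\omega\qquad\mbox{at }t=t_1.
\end{equation}
Then $|m_1^a(f)-\nabla h(a,t_1)|\le C\tau_1^\delta$, where $C$ is independent of $t_1$ and $f$.
\end{itemize}
\end{lemma}
\pf{Proof.}
By Lemma~\ref{Lreg}, every solution satisfies \eqref{hyp} at a fixed later time, after division by a constant multiple of $\|f\|_\infty$. It is therefore enough to prove all the assertions under \eqref{hyp}. The constants below are independent of $t_1$. By \eqref{v}, the estimate
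\begin{equation}\label{K}
|v|\le C\omega^K\qquad\mbox{in }\R^N\times[t_1,T)
\end{equation}
holds with $K=0$.

We first draw consequences from \eqref{K} for a given $K\in[0,1]$. We claim that $|\nabla^kv|\le C\ell^{-k}\omega^K$ for $k\le3$. Let $k\ge1$ and assume this for lower orders. Lemma~\ref{Lder} gives $|\nabla^jV|\le C\tau^{-1}\ell^{-j}$. We differentiate \eqref{v} and use $V\ge0$, \eqref{hyp} and \eqref{Som} to obtain
$$
|\nabla^kv(t)|\le C\omega(t)^K\tau^{-\frac12}\Big[\tau_1^{\frac12}\ell(t_1)^{-k}+\int_{t_1}^t(T-s)^{-\frac12}\ell(s)^{-k}\,ds\Big]\le C\ell^{-k}\omega(t)^K,
$$
because $k(1+\delta)>1$. This proves the claim. Next we split \eqref{Lam} at $|y|=\ell$. For $|y|\le\ell$ we have $\omega(x+y,t)\le2\omega(x,t)$, and for $|y|>\ell$ we use \eqref{om}. With \eqref{gain}, this gives
\begin{equation}\label{Lv}
|\nabla^k\Lambda v|\le C\ell^{-k}\big(\ell^{-\theta}+\tau^{-\frac12}\ell^{-\frac\theta2}\big)\omega^K\le C\tau^{\delta-1-\frac k2}\omega^K,\qquad k=0,1.
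\end{equation}
By \eqref{h} and Lemma~\ref{Lder} we conclude that
\begin{equation}\label{ht}
|\nabla^k\partial_th|\le C_L\,\tau^{\delta-1+\frac{K-k}2}\qquad\mbox{for }|x-a|\le L\sqrt\tau,\quad k=0,1.
\end{equation}
The case $K=k=0$ proves assertion~(a).

Now let $m_0^a(f)=0$. We show that \eqref{K} for $K$ implies \eqref{K} for $K':=\min\{1,K+\delta\}$. Integrating \eqref{ht} over $(t,T)$, we get
\begin{equation}\label{ha}
|h(a,t)|\le C\tau^{\delta+\frac K2}.
\end{equation}
By \eqref{hyp} and the first estimate of Lemma~\ref{Lder}, $|\nabla h(x,t_1)|\le C$ for $|x-a|\le\sqrt{\tau_1}$. Integrating \eqref{ht} over $(t_1,t)$, we get $|\nabla h|\le C\tau^{(K'-1)/2}$ for $|x-a|\le\sqrt\tau$. Hence $|v|\le C\tau^{K'/2}$ in this region.

If $|x-a|>\sqrt\tau$, we put $d:=\min\{1,|x-a|\}$ and $s:=\max\{t_1,T-|x-a|^2\}$. Then $|v(x,s)|\le Cd^{K'}$, either by \eqref{hyp} or by what was just shown. Moreover $T-s\le d^2$, and $\omega(x,\cdot)\asymp d$ on $[s,T)$. Since $V\ge0$, it follows from \eqref{v} and \eqref{Lv} that
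$$
|v(x,t)|\le|v(x,s)|+\int_s^t|\Lambda v(x,r)|\,dr\le Cd^{K'}+Cd^{K+2\delta}\le C\omega(x,t)^{K'}.
$$

After finitely many steps \eqref{K} holds with $K=1$. Then \eqref{ht} gives
$$
|\nabla h(x,t)-\nabla h(x,s)|\le C_L(T-s)^\delta\qquad\mbox{for }|x-a|\le L\sqrt\tau,\quad t_1\le s\le t.
$$
Taking $x=a$, we see that $m_1^a(f)$ exists, is bounded and satisfies (c). Letting $t\to T$ and then $s\to T$, we see that $\nabla h\to m_1^a(f)$ uniformly for $|x-a|\le L\sqrt\tau$. Together with \eqref{ha}, this yields \eqref{jet}.\qed

If $t_1$ is close to $T$, then these coefficients can be prescribed approximately.
\begin{lemma}\label{Ltilt}
Let $\chi\in C_c^\infty(\R^N)$ with $\chi(a)=0$. For each $t_1$ there is a unique $b\in\R$ such that $f_\chi:=(\chi-b)u(t_1)^p\in\ker m_0^a$. As $t_1\to T$,
$$
m_1^a(f_\chi)\to\nabla\chi(a),\qquad\liminf m_0^{a'}(f_\chi)\ge1\quad\mbox{if $a'\in\Sigma$ and $\chi(a')=1$}.
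$$
\end{lemma}
\pf{Proof.}
Since $\Lambda(u^p)\le pu^{p-1}\Lambda u$, the function $u^p$ is a subsolution of \eqref{lin}. Hence $m_0^{a'}(u(t_1)^p)\ge1$ for all $a'\in\Sigma$, and $b$ is uniquely determined. For $f=\chi u(t_1)^p$ we have $|v(t_1)|\le C\omega(t_1)$. So \eqref{v} and \eqref{Som} give $|v(a,t)|\le C\sqrt{\tau_1}$, and thus
\begin{equation}\label{small}
|m_0^a(\chi u(t_1)^p)|\le C\sqrt{\tau_1},\qquad|b|\le C\sqrt{\tau_1}.
\end{equation}
By Lemma~\ref{Lder}, $f_\chi$ then satisfies \eqref{hyp} up to a factor independent of $t_1$. For $f_\chi$ we have $h(t_1)=\chi-b$, so Lemma~\ref{Llin}~(c) gives the first assertion. For the second, we write
$$
f_\chi=(\chi-1)u(t_1)^p+(1-b)u(t_1)^p
$$
and apply the argument for \eqref{small} to $\chi-1$ at the point $a'$.\qed

The next lemma is the source of genericity. It uses the fact that a convex function of one variable is twice differentiable almost everywhere.
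\begin{lemma}\label{Lgen}
For $\varphi$ in a dense subset of $\cO$, the linear space
$$
Y:=\big\{\psi\in X:\|P(t,0)\psi\|_\infty=O(\tau^{-\gamma-\frac12})\mbox{ as }t\to T\big\}
$$
is such that $Y+\R\varphi$ is dense in $X$.
\end{lemma}
\pf{Proof.}
Since $\cO$ is open, it suffices to approximate an everywhere positive $\varphi_0\in\cO$. Put $T_0:=T(\varphi_0)$ and
$$
\rho(\phi):=\inf\{r>0:T(\phi/r)\ge T_0\},\qquad\phi\in X_+.
$$
By Lemma~\ref{Lconv}~(a), the finite function $\rho$ is convex, nondecreasing and positively homogeneous. By Lemma~\ref{Lconv}~(c), $\rho(\varphi_0)=1$.

Let $\epsilon>0$ be small. We choose compactly supported $\psi_j\in X$, $j\ge1$, with dense linear span and with $|\psi_j|\le2^{-j}\epsilon\varphi_0$. For $\eta\in(-1,1)^{\bf N}$ we set $\phi_\eta:=\varphi_0+\sum_j\eta_j\psi_j$. The function $\eta\mapsto\rho(\phi_\eta)$ takes values in $[1-\epsilon,1+\epsilon]$, is continuous in the product topology, and is convex in each variable. By Fubini's theorem for the product of the uniform measures, there is an $\eta$ at which it has a second order Taylor expansion in every single variable $\eta_j$.

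Put $\varphi:=\phi_\eta/\rho(\phi_\eta)$. Then $\|\varphi-\varphi_0\|_\infty\le C\epsilon$, so $\varphi\in\cO$. Since $\rho(\varphi)=1$ and $T$ is continuous at $\varphi$, we have $T(\varphi)=T_0$. Fix $j$. By homogeneity there are $b\in\R$ and $A>0$ such that
$$
\rho(\varphi+\nu\psi_j)<r_\nu:=1+b\nu+A\nu^2\qquad\mbox{for small }\nu\ne0.
$$
Thus $T((\varphi+\nu\psi_j)/r_\nu)\ge T_0$. By Lemma~\ref{Lconv}~(c), the solution with the initial function
$$
\frac{1-\nu^2}{r_\nu}(\varphi+\nu\psi_j)=\varphi+\nu(\psi_j-b\varphi)+O(\nu^2)
$$
is at most $C|\nu|^{-2\gamma}$ on $[0,T_0)$. By \eqref{size}, the operator $P(t,0)$ associated with $\varphi$ has norm at most $C\tau^{-\gamma-1}$. Hence Lemma~\ref{Lconv}~(b) yields
$$
\nu\,P(t,0)(\psi_j-b\varphi)\le C|\nu|^{-2\gamma}+C\nu^2\tau^{-\gamma-1}.
$$
Choosing $\nu=\pm\sqrt\tau$, we see that $\psi_j-b\varphi\in Y$. Since $j$ is arbitrary, the lemma follows.\qed

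\pf{Proof of Theorem~\ref{T2}, second part.}
We prove that $\cG$ is dense in $\cB$. By Theorem~\ref{T1}~(b), it suffices to show that each $\varphi$ given by Lemma~\ref{Lgen} belongs to $\cG$. Let $a\in\Sigma$, $t_1\in[t_0,T)$ and $Y_1:=P(t_1,0)Y$. By Lemma~\ref{Lrange}, the closure $\overline{Y_1}$ has codimension at most one in $X$. For $f\in Y_1$ we have $h(a,t)=O(\sqrt\tau)$, so that $m_0^a(f)=0$. Since $m_0^a\ne0$, it follows that
\begin{equation}\label{ker}
\ker m_0^a=\overline{Y_1}\qquad\mbox{for all }a\in\Sigma\mbox{ and }t_1\in[t_0,T).
\end{equation}
If $\Sigma$ contained two points $a\ne a'$, then Lemma~\ref{Ltilt} would give $\ker m_0^a\ne\ker m_0^{a'}$ for $t_1$ close to $T$. Hence $\Sigma=\{a\}$.

Suppose that $Q_a(e)=0$ for some $e\ne0$, and let $f\in Y_1$. We apply \eqref{prof} and \eqref{jet} with $\xi=Le$ to get
$$
L\,|m_1^a(f)\cdot e|\le\kappa^{-p}\limsup_{t\to T}\tau^{\gamma+\frac12}\|z(t)\|_\infty<\infty\qquad\mbox{for every }L>0.
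$$
So $m_1^a(f)\cdot e=0$ on $Y_1$. By \eqref{ker} and continuity, the same holds on $\ker m_0^a$. For $t_1$ close to $T$ this contradicts Lemma~\ref{Ltilt} with $\nabla\chi(a)=e$. Therefore $\varphi\in\cG$, and assertion~(b) is proved.

It remains to prove assertion~(c). Here $u(t)$ is radially symmetric and nonincreasing. Thus $\Sigma$ is $\{0\}$ or a closed ball centered at $0$, and $Q_0$ is a multiple of $|\xi|^2$. Let $\bar y$ be the reflection of $y$ in $\{y_1=0\}$. By ({\bf G})-(i), the kernel $G(x-y,r)-G(x-\bar y,r)$ is nonnegative for $x_1,y_1\ge0$, and for fixed $r$ it is at least $cx_1y_1$ on bounded sets. Since $pu^{p-1}$ is even and positive, \eqref{lin} has a comparison principle in $\{x_1\ge0\}$ for functions odd in $x_1$. The function $-\partial_1u$ is such a solution, and
$$
-\partial_1u(t_1)\ge S(t_1-t_0)(-\partial_1u(t_0))\ge cx_1\qquad\mbox{for }|x|\le1,\ x_1\ge0,
$$
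where $t_1>t_0$ and $c$ depends on $t_1$.

Let $\chi\in C_c^\infty(B(0,1))$ be odd in $x_1$, with $\partial_1\chi(0)=1$. By symmetry, $b=0$ in Lemma~\ref{Ltilt}. We fix $t_1$ so close to $T$ that $m_1^0(f_\chi)\cdot e_1>0$. By comparison, $-\partial_1u\ge cP(t,t_1)f_\chi$ in $\{x_1\ge0\}$ for $t\ge t_1$. We divide by $u^p$, note that $-u^{-p}\partial_1u=\partial_1w$, and differentiate at $x=0$. As $t\to T$ we obtain
$$
2Q_0(e_1)\ge c\,m_1^0(f_\chi)\cdot e_1>0.
$$
Thus $Q_0$ is positive definite. By \eqref{iso} the origin is isolated in $\Sigma$, and so $\Sigma=\{0\}$.\qed

\section{Proof of Theorem~\ref{T3}}
We may assume that $a=0\in\Sigma$. We write $Q:=Q_0$ and
$$
\beta:=\gamma-1-\frac N2,
$$
so that $p\le p_*$ if and only if $\beta\ge0$. The proof rests on an upper bound with an arbitrarily small loss.
\begin{lemma}\label{Lup}
Let $\varphi\in\cG$ and $0<\epsilon<\gamma$. Then, in $\R^N\times[t_0,T)$,
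\begin{align}
u&\le C\tau^{-\epsilon}\omega^{2\epsilon-2\gamma}&&\mbox{if }\beta<0,\label{up1}\\
u&\le C\tau^{-\epsilon}\big(\omega^{2\epsilon-2\gamma}+\tau^{-\beta}\omega^{-N-\theta}\big)&&\mbox{if }\beta\ge0.\label{up2}
\end{align}
\end{lemma}
\pf{Proof.}
Let $R:=\max\{2,\gamma/\epsilon\}$ and $L:=L_R$. Outside $H_R(t)$ we have $u^{p-1}\le\epsilon/\tau$. By \eqref{trap},
$$
(\partial_t+\Lambda)(\tau^\epsilon u)\le C\tau^{\epsilon-\gamma-1}{\bf 1}_{B(0,L\sqrt\tau)}.
$$
Therefore
$$
\tau^\epsilon u(x,t)\le C+C\int_\tau^1\sigma^{\epsilon-\gamma-1}\big[S(\sigma-\tau){\bf 1}_{B(0,L\sqrt\sigma)}\big](x)\,d\sigma.
$$
If $2L\sqrt\sigma\ge|x|$, we bound the bracket by one. Otherwise Lemma~\ref{Lmom} bounds it by $C\sigma^{1+N/2}|x|^{-N-\theta}$. This gives
$$
\tau^\epsilon u\le C\omega^{2\epsilon-2\gamma}+C\omega^{-N-\theta}\int_\tau^{\omega^2}\sigma^{\epsilon-\beta-1}\,d\sigma.
$$
If $\beta<0$, the last term is at most $C\omega^{2\epsilon-2\gamma+2-\theta}$. If $\beta\ge0$, the integral is at most $C\tau^{-\beta}$.\qed

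\pf{Proof of Theorem~\ref{T3}~(a).}
We take $\epsilon$ with $p\epsilon<1$ in \eqref{up1}. Since $\tau\le\omega^2$, we have $\tau u^p\le C\omega^{-2\gamma}$. Let $x\ne0$, $d:=\min\{1,|x|\}$, $t_0\le s<t<T$ and $\sigma:=T-s$. We split $u(s)^p$ at $|y|=d/2$ and apply Lemma~\ref{Lmom} to the inner part. Then
\begin{equation}\label{dom}
[S(t-s)u(s)^p](x)\le Cd^{-2\gamma-2}\Big(\frac{d^2}\sigma\Big)^{p\epsilon}+Cd^{-N-\theta}\int_{|y|<d}(|y|+\sqrt\sigma)^{-2\gamma}\,dy.
\end{equation}
The right-hand side is independent of $t$, and it is integrable in $\sigma\in(0,1)$ because $2\gamma<N+2$. By \eqref{Duh}, $u$ is bounded outside every neighborhood of $0$, so that $B(u)=\{0\}$. The limit $u(x,T)$ exists by dominated convergence.

Now fix $r\in(0,1)$ and let $d=|x|\to0$. Put $s_*:=T-rd^2$. Integrating \eqref{dom} over $0<\sigma<rd^2$, we get
$$
0\le u(x,T)-[S(rd^2)u(s_*)](x)\le Cd^{-2\gamma}\big(r^{1-p\epsilon}+d^{2-\theta}\big).
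$$
By Lemma~\ref{Lder} and \eqref{gain},
$$
\|S(rd^2)u(s_*)-u(s_*)\|_\infty\le rd^2\|\Lambda u(s_*)\|_\infty=o(d^{-2\gamma}).
$$
By \eqref{prof}, $d^{2\gamma}u(x,s_*)=\kappa(r+Q(x/d))^{-\gamma}+o(1)$. Letting $d\to0$ and then $r\to0$, we conclude that $Q(x)^\gamma u(x,T)\to\kappa$.\qed

\pf{Proof of Theorem~\ref{T3}~(b).}
Since $\beta\ge0$, we have $\mu(t)\to\infty$. An integration by parts gives
\begin{equation}\label{mu}
\int_{t_0}^t(t-s)(T-s)^{-\beta-2}\,ds=\frac{\mu(t)}{\beta+1}+O(1).
\end{equation}
Let $\varphi\in\cO$. By \eqref{core}, the integral of $u(t)^p$ over $B(0,\sqrt\tau)$ is at least $c\tau^{-\beta-2}$. Hence \eqref{Duh}, ({\bf G})-(ii) and \eqref{mu} imply that
$$
u(x,t)\ge c(1+|x|)^{-N-\theta}(\mu(t)-C)\to\infty\qquad\mbox{for every }x\in\R^N.
$$

Let $\varphi\in\cG$. Since $(p-1)\beta=\beta/\gamma<1$, we can choose $\epsilon\in(0,1-\theta/2)$ with $p(\beta+\epsilon)<\beta+1$. As $2\gamma\ge N+2$, it follows from \eqref{up2} that
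\begin{equation}\label{tail}
\tau^\gamma u(\sqrt\tau\,\xi,t)\le C(1+|\xi|)^{-N-\theta}\qquad\mbox{for }\sqrt\tau\,|\xi|\le1.
\end{equation}
Let $x$ range over a compact subset of $\R^N\setminus\{0\}$, and take $r\in(0,1)$ with $|x|\ge2r$ there. Put $F(t):=u(t)^p{\bf 1}_{B(0,r)}$. By \eqref{prof}, \eqref{tail} and dominated convergence,
\begin{equation}\label{moments}
\int F(t)\,dy=\big(\|\Phi^p\|_1+o(1)\big)\tau^{-\beta-2},\qquad
\int|y|^{\frac\theta2}F(t)\,dy\le C\tau^{-\beta-2+\frac\theta4}.
\end{equation}
By \eqref{up2} we also have $\|u(t)^p-F(t)\|_\infty\le C\tau^{-p(\beta+\epsilon)}$. We apply Lemma~\ref{Lmom} with $K=\theta/2$ in \eqref{Duh} and obtain
\begin{equation*}
\begin{split}
&\Big|u(x,t)-\int_{t_0}^tG(x,t-s)\Big(\int F(s)\,dy\Big)ds\Big|\\
&\qquad\le C+C\int_{t_0}^t\Big[(T-s)^{-\beta-1+\frac\theta4}+(T-s)^{-p(\beta+\epsilon)}\Big]ds=o(\mu(t)).
\end{split}
\end{equation*}
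In the integral on the left, the times $s$ at a fixed distance from $T$ contribute only $O(1)$. Thus ({\bf G})-(iii), \eqref{mu} and \eqref{moments} give
$$
\frac{u(x,t)}{\mu(t)}\to\frac{c_{N,\theta}}{|x|^{N+\theta}}\,\frac{\|\Phi^p\|_1}{\beta+1}
$$
uniformly on the compact set. Finally, $\Phi^p=\gamma\Phi+\frac12\xi\cdot\nabla\Phi$, whence
$$
\|\Phi^p\|_1=\Big(\gamma-\frac N2\Big)\|\Phi\|_1=(\beta+1)\|\Phi\|_1.
$$
This finishes the proof of Theorem~\ref{T3}.\qed

\end{document}
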